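\documentclass[10pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsfonts,amsthm,amssymb,mathtools,microtype}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\bS}{\mathbb S}
\newcommand{\HH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
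\newcommand{\cZ}{\mathcal Z}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\jet}{jet}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}

\title{Small-time global exact controllability of nonlinear Schr\"odinger equations with three trigonometric potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the Schr\"odinger equation on the circle with nonlinearity $\kappa|\psi|^{2p}\psi$, controlled only through the potentials $\mathbf1,\cos x,\sin x$. For every integer $p\ge1$ and every $\kappa\ne0$, we prove that any real-analytic state of unit mass can be steered exactly to any other one in any positive time. No further state can be reached from these, so the reachable set is completely determined. The statement is false for $\kappa=0$, where the width of the strip of analyticity is conserved.

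The proof uses travelling waves with complex singularities close to the real axis. The singularities are produced by the nonlinearity. They couple the three potentials to all high modes, and they can be displaced by the control.
\end{abstract}

\medskip\noindent
\textbf{2020 Mathematics Subject Classification:} Primary 93B05; Secondary 35Q55, 35A20, 93C20.

\noindent
\textbf{Keywords:} Nonlinear Schr\"odinger equation, bilinear control, global exact controllability, reachable set, complex singularities, Gevrey classes.

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

This paper is concerned with the exact controllability of the equation
\begin{equation}\label{E:NLS}
i\partial_t\psi=-\partial_x^2\psi+\kappa|\psi|^{2p}\psi+W(t,x)\psi,
\qquad x\in\T=\R/2\pi\Z,
\end{equation}
where $p\ge1$ is an integer, $\kappa\in\R$, and
\begin{equation}\label{E:W}
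W(t,x)=u_0(t)+u_1(t)\cos x+u_2(t)\sin x.
\end{equation}
The real amplitudes $u=(u_0,u_1,u_2)$ are the controls. For $p=1$, this is the Gross--Pitaevskii model of a condensate in an optical lattice of variable depth and position; see~\cite{Dio24}. The mass $\|\psi\|_{L^2}^2$ is conserved, and we take the states on the unit sphere $\bS$ of $L^2(\T;\C)$.

Nersesyan~\cite{NerII} proved that this system is approximately controllable in $H^s\cap\bS$ in any positive time. It is not exactly controllable there, because smooth potentials preserve the regularity of the state. The exact results of~\cite{NerII,BDR} concern a different system, in which two singular potentials are added to~\eqref{E:W}. This leaves open the question of which states can be reached with the potential~\eqref{E:W} itself. We answer it for all real-analytic initial states.

\subsection*{Global exact controllability}

Let $C^\omega$ be the space of real-analytic functions $\T\to\C$.

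\begin{mainthm}\label{T:A}
Let $p\ge1$ be an integer and $\kappa\ne0$. For any $T>0$ and any $\psi_0,\psi_1\in C^\omega\cap\bS$, there are a piecewise smooth control $u:[0,T]\to\R^3$ and a solution $\psi\in C([0,T];H^1)$ of~\eqref{E:NLS},~\eqref{E:W} such that
$$
\psi(0)=\psi_0,\qquad\psi(T)=\psi_1.
$$
\end{mainthm}

The nonlinearity may be focusing or defocusing, of any strength, and there are no exceptional values of $\kappa$ other than zero. The two states may have zeros, and their strips of analyticity may be different and arbitrarily thin. The amplitude $u_0$ only changes the constant phase, so two controls suffice if this phase is disregarded.

\subsection*{The reachable set}

Both assumptions of Theorem~\ref{T:A} are necessary. Let $\mathcal A_T(\psi_0)$ be the set of final values $\psi(T)$ of the solutions $\psi\in C([0,T];H^1)$ of~\eqref{E:NLS},~\eqref{E:W} with $\psi(0)=\psi_0$ and $u\in L^1(0,T;\R^3)$. The \emph{width} of $\psi\in C^\omega$ is the supremum of the numbers $a$ such that $\psi$ is holomorphic in the strip $|\Imag z|<a$.

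\begin{mainthm}\label{T:B}
Let $\psi_0\in C^\omega\cap\bS$ and $T>0$.
\begin{itemize}
\item[\textup{(i)}] If $\kappa\ne0$, then $\mathcal A_T(\psi_0)=C^\omega\cap\bS$.
\item[\textup{(ii)}] If $\kappa=0$, then every element of $\mathcal A_T(\psi_0)$ has the same width as $\psi_0$.
\end{itemize}
In particular, the system is exactly controllable on $C^\omega\cap\bS$ if and only if $\kappa\ne0$.
\end{mainthm}

Thus the linear equation has a conserved quantity that no control can change, and an arbitrarily weak nonlinearity removes this obstruction. Our argument is one-dimensional and gives no bound on the size of the control. It also uses Galilean invariance, so we do not treat an additional fixed potential. The theorems of~\cite{NerII,BDR} on states of finite regularity are not consequences of ours.

\subsection*{Previous work}

For bounded bilinear control operators, reachable sets have empty interior in an infinite-dimensional Banach phase space. This is the obstruction of Ball, Marsden, and Slemrod~\cite{BMS82}; see~\cite{CT19} for nonlinear equations. Beauchard~\cite{Bea05} and Beauchard and Laurent~\cite{BL10} obtained local exact controllability on an interval by working in spaces that the control operator does not preserve. Their hypothesis is a polynomial lower bound on the coefficients that couple the ground state to the other modes.

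On the circle, such a bound requires singular potentials. With five potentials, two of them singular, Nersesyan~\cite{NerII} proved small-time global exact controllability in $H^2\cap\bS$ when $2p\kappa(2\pi)^{-p}>-4$. Buffe, Duca, and Robert~\cite{BDR} obtained small-time exact controllability at low regularity, between plane waves and within a class of nowhere vanishing states. They use two singular potentials for nonresonant $\kappa$ and four otherwise.

For controls acting through finitely many Fourier modes, the main tool is the method of Agrachev and Sarychev~\cite{AS05}. Its bilinear version is due to Duca and Nersesyan~\cite{DN}. It led to small-time approximate controllability of the linear equation in $L^2$~\cite{BP} and of~\eqref{E:NLS} in Sobolev spaces~\cite{NerI,NerII}. The method also gives exact controllability of finite-dimensional projections~\cite{AS05,Shi07,Sar12}. For the full state, there are negative results in spaces of finite smoothness~\cite{Shi08,Sar12}. We are not aware of an earlier paper that identifies the reachable set of a nonlinear PDE controlled through finitely many Fourier modes.

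Spaces of analytic functions are also used in boundary control. Laurent and Rosier~\cite{LR20} and Laurent, Rivas, and Rosier~\cite{LRR} prove local exact controllability of nonlinear equations in such spaces. We borrow two of their ideas: the comparison of time and space derivatives, and the Cauchy problem in the space variable with Gevrey data. Other borrowed techniques are credited where they appear.

\subsection*{Outline of the proofs}

When~\eqref{E:NLS} is linearized at a solution $\varphi$, the control enters through $\varphi$, $\varphi\cos x$, and $\varphi\sin x$. If $\varphi$ is constant, only the lowest modes are affected. Suppose instead that $\varphi$ has a complex singularity at distance $\rho$ from the real axis. Then one expects the control to act on the mode $k$ with strength about $e^{-\rho|k|}$. This is enough to cancel a perturbation whose modes are of size $e^{-a|k|}$ with $a>\rho$. As in Coron's return method~\cite{Cor07}, we therefore choose the reference solution for the sake of its linearization.

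We construct travelling waves with arbitrarily small $\rho$ and at most two singularities per period on the line $\Imag z=\rho$. The contributions of two singularities cannot cancel for $\cos x$ and $\sin x$ at once, and we obtain the expected lower bound for \emph{every} large $|k|$. An iteration on shrinking time intervals then steers a set of finite codimension exactly to the wave.

The states in this set are close to $\varphi$ in a norm that measures regularity in time, and they need not have width larger than $\rho$. To reach them, we show that a small control pushes the singularities of $\varphi$ away from the real axis. By time reversal, a state $\chi$ of width greater than $\rho$ is steered exactly to $\varphi$. For $a$ slightly larger than $\rho$, the same control takes a neighborhood of $\chi$ in the analytic norm of width $a$ into the region where the iteration applies.

It remains to approach $\chi$ in this analytic norm. Transport by diffeomorphisms, as used in~\cite{BP,NerI}, deforms the strip, and we replace it by a fast moving lattice that accelerates the free evolution. The approximation depends continuously on finitely many parameters, and Brouwer's theorem takes care of the finite codimension.

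Section~\ref{S:1} introduces the function spaces. Approximate controllability is proved in Section~\ref{S:2}. Section~\ref{S:3} describes the wave and its linearization, and Section~\ref{S:4} completes the proofs of Theorems~\ref{T:A} and~\ref{T:B}. The appendices contain the construction of the wave and the perturbation theory of its singularities.

\section{Preliminaries}\label{S:1}

Let $\HH_N$ be the space of real trigonometric polynomials of degree at most $N$. Potentials are real and $2\pi$-periodic in $x$, and a \emph{control} is a potential with values in $\HH_1$. We write $U(t)=e^{it\partial_x^2}$ and $\cN(\psi)=\kappa|\psi|^{2p}\psi$. For functions of $(t,x)$, a prime denotes the space derivative.

A function $f$ on $\R$ has \emph{twist} $\gamma\in\R$ if $f(x+2\pi)=e^{2\pi i\gamma}f(x)$. Its mass is $\int_0^{2\pi}|f|^2\,\dd x$. For $a\ge0$, let $A_a$ be the space of functions with
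$$
f=\sum_{k\in\gamma+\Z}\hat f(k)e^{ikx},\qquad
\|f\|_a=\sum_ke^{a|k|}|\hat f(k)|<\infty.
$$
The twist will be clear from the context. These norms are submultiplicative and invariant under $U(t)$ and complex conjugation. The holomorphic extension of $\bar f$ is $\tilde f(z)=\overline{f(\bar z)}$. Shifting the contour gives
\begin{equation}\label{E:Cauchy}
\|f\|_a\le Cd^{-1}\sup_{|\Imag z|\le a+d}|f(z)|,\qquad0<d\le1.
\end{equation}

By contraction in the Duhamel formula, equation~\eqref{E:NLS} is locally well posed for $(\psi_0,W)\in A_a\times L^1(0,T;A_a)$. The data whose solutions exist on $[0,T]$ form an open set, on which the solution map is smooth over $\R$. The mass is conserved. For potentials that are smooth in $x$, Sobolev regularity persists as long as the solution exists in $A_0$, by the usual product estimates.

We use translations, constant phases, and two further symmetries. The Galilean transformation
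\begin{equation}\label{E:Gal}
\psi\mapsto e^{i\gamma x-i\gamma^2t}\psi(t,x-2\gamma t),\qquad W\mapsto W(t,x-2\gamma t)
\end{equation}
identifies periodic solutions with solutions of twist $\gamma$. With $f^\sharp(x)=\overline{f(-x)}$, the time reversal
\begin{equation}\label{E:rev}
\psi(t)\mapsto\psi(T-t)^\sharp,\qquad W\mapsto W(T-t,-x)
\end{equation}
preserves the twist. Both send controls to controls.

\begin{proposition}\label{P:persist}
If $\psi_0\in C^\omega\cap\bS$, then $\mathcal A_T(\psi_0)\subset C^\omega\cap\bS$. If $\kappa=0$, the width is conserved.
\end{proposition}

\begin{proof}
We use Angenent's parameter trick~\cite{Ang90}. Regard $\psi$ and $\bar\psi$ as independent unknowns and allow complex $W$. Near the given data, the final state is a holomorphic function of the data in $(H^1)^2\times L^1(0,T;H^1)$. The translated data $(\psi_0(\cdot+y),\tilde\psi_0(\cdot+y),W(\cdot,\cdot+y))$ are holomorphic in $y$ near $0$. Hence $y\mapsto\psi(T,x+y)$ has a holomorphic extension near $0$, for every $x$. For $\kappa=0$, the equation is globally well posed in every $A_a$ in both time directions, which gives the second assertion.
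\end{proof}

We next introduce norms that measure regularity in time. Let $(\mu_n)_{n\ge1}$ be a positive nonincreasing sequence tending to $0$, and set $m_0=1$, $m_n=\mu_1\cdots\mu_n$. Let $\cJ$ be the space of formal series $\sum_nf_n\mathsf t^n$ with finite norm $\sum_nm_n\|f_n\|_a$. This norm is submultiplicative, since $m_{n+l}\le m_nm_l$. The \emph{jet} of a smooth function is
$$
\jet f(t)=\sum_{n\ge0}\frac{\partial_t^nf(t)}{n!}\,\mathsf t^n.
$$
We use the choices $\mu_n=n^{-1/3}$ and $\mu_n=\sigma^2/(4n-2)$. In the second case, we write $\cJ=\cJ_{\sigma,a}$, and
$$
\|\jet f(t)\|_{\sigma,a}=\sum_{n\ge0}\frac{\sigma^{2n}}{(2n)!}\|\partial_t^nf(t)\|_a.
$$
For $f=e^{i\omega t}$ with $\omega\in\R$, this equals $\cosh(\sigma|\omega|^{1/2})$. A function of $t$ is called \emph{Gevrey} if $|g^{(n)}|\le C^{n+1}(n!)^{5/4}$. There are Gevrey cutoff functions, and the jet of a Gevrey function is continuous in $\cJ$ for both choices.

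Consider, on a compact interval $I$, an equation
\begin{equation}\label{E:gen}
i\partial_t\psi=-\psi''+F(t,\psi),
\end{equation}
where $F$ is a polynomial in $\psi,\bar\psi$ that respects the twist. We assume that its coefficients are smooth in $(t,x)$ and have jets in $C(I;\cJ)$. Replacing the coefficients by their jets gives the \emph{lifted equation}, whose unknown takes values in $\cJ$. It is locally well posed, with smooth dependence on the initial value and the coefficients.

\begin{lemma}\label{L:jet}
Let $\psi\in C(I;A_a)$ be a smooth solution of~\eqref{E:gen} with $\jet\psi(t_0)\in\cJ$ for some $t_0\in I$. Then $\jet\psi$ belongs to $C(I;\cJ)$ and solves the lifted equation.
\end{lemma}

\begin{proof}
The lifted equation is triangular, and $\jet\psi$ satisfies it coefficient by coefficient. By uniqueness, it suffices to show that its solution with initial value $\jet\psi(t_0)$ exists on all of $I$. Replacing $\mu_n$ by $\min\{\mu_n,\e\}$ gives an equivalent submultiplicative norm. By dominated convergence, the distance in this norm from a series to its constant term tends to $0$ with $\e$, uniformly on compact subsets of $\cJ$. Thus, for small $\e$, the initial value and the coefficients of the lifted equation are arbitrarily close to those of~\eqref{E:gen}. Gronwall's inequality, whose constants do not depend on $\e$, shows that the lifted solution stays close to $\psi$ on $I$.
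\end{proof}

Finally, we recall Nersesyan's lemma on the removal of zeros~\cite[Lemma~2.4]{NerII}.

\begin{lemma}\label{L:zeros}
For any $\psi_0\in H^1(\T)\setminus\{0\}$ and $T>0$, there are $\tau\in(0,T)$ and $\theta\in C^\infty(\T;\R)$ such that $U(\tau)(e^{i\theta}\psi_0)$ has no zeros on $\T$.
\end{lemma}

The conclusion is stable under $H^1$ perturbations of $\theta$, so we may take $\theta$ to be a trigonometric polynomial.

\section{Global approximate controllability in analytic norms}\label{S:2}

The following theorem is a version of approximate controllability with finitely many parameters. It holds for all $\kappa\in\R$.

\begin{theorem}\label{T:approx}
For any $\psi_0\in C^\omega\cap\bS$ and $T>0$, there is $a_0>0$ with the following property. Let $0<a<a_0$, and let $\chi\in A_a$ have twist $\gamma$, mass one, and no real zeros. Let $\Pi$ be a real-linear map from $A_a$ onto a finite-dimensional normed space $E$, continuous for the $L^2$ norm. Then $\Pi$ has a linear right inverse $\iota$ such that, for every $\eta>0$ and every sufficiently small $R>0$, there is a continuous map $\Gamma:\{\alpha\in E:|\alpha|\le R\}\to A_a$ for which
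\begin{equation}\label{E:Gamma}
\|\Gamma(\alpha)-\chi-\iota\alpha\|_a\le\eta R,
\end{equation}
and every $\Gamma(\alpha)$ of mass one is reached from $e^{i\gamma x}\psi_0$ at time $T$ with a smooth control.
\end{theorem}

By~\eqref{E:Gal}, it suffices to treat $\gamma=0$, which we assume throughout this section. For a potential $W$ on a given time interval, let $P_W$ be the propagator over that interval of the linear equation
\begin{equation}\label{E:lin}
i\partial_t\psi=-\psi''+W\psi.
\end{equation}

\subsection{Reduction to the linear equation}

The next proposition is an analytic version of the Agrachev--Sarychev argument, with the phase conjugation of~\cite{DN}. The norms with decreasing width follow~\cite{Che04}.

\begin{proposition}\label{P:AS}
Let $0<a<a_0$, and let $\alpha\mapsto(\psi_0^\alpha,W^\alpha)\in A_{a_0}\times L^1(0,T;A_{a_0})$ be continuous on a compact metric space. For any $\e>0$, there are smooth controls such that the solutions of~\eqref{E:NLS} starting from $\psi_0^\alpha$ exist in $A_a$ on $[0,T]$, and their final states are continuous in $\alpha$ and within $\e$ of $P_{W^\alpha}\psi_0^\alpha$ in $A_a$.
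\end{proposition}

\begin{proof}
We omit $\alpha$; all limits below are uniform in it. The solution $\psi$ of~\eqref{E:lin} solves~\eqref{E:NLS} with the potential $W-\kappa|\psi|^{2p}$. By truncation and mollification, we approximate this potential by a continuous family in $C^\infty([0,T];\HH_{N+1})$ for some $N$. By induction, it suffices to prove the following for $N\ge1$ and arbitrary $a<a_0$. If $\psi\in C([0,T];A_{a_0})$ solves~\eqref{E:NLS} with such a family $W$, then $\psi(T)$ can be approximated in $A_a$ using a continuous family in $C^\infty([0,T];\HH_N)$.

\emph{Step~1. The new potential.} We have
$$
(\cos(Nx+b)+\cos x)^2+(\sin(Nx+b)-\sin x)^2=2+2\cos((N+1)x+b).
$$
Combining these identities for $b=0,\pi/2,\pi,3\pi/2$ with strictly positive coefficients, we write
$$
W=W^0+\sum_{l=1}^8(\theta_l')^2,
$$
where $W^0$ and $\theta_l$ are continuous families in $C^\infty([0,T];\HH_N)$. Divide $[0,T]$ into $n$ equal intervals. Choose real $\beta_{1,n},\dots,\beta_{8,n}\in C_c^\infty(0,T)$ with disjoint supports of measure at most $1/n$, such that $\beta_{l,n}^2$ has mean one on each interval. Then $\|\beta_{l,n}\|_{L^1}\to0$. Put $\zeta_n=\sum_l\beta_{l,n}\theta_l$.

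The function $e^{-i\zeta_n}(\psi+v)$ solves~\eqref{E:NLS} with the $\HH_N$-valued potential $W^0+\partial_t\zeta_n$ if and only if
\begin{equation}\label{E:v}
i\partial_tv+v''=2i\zeta_n'v'+W_nv+\cN(\psi+v)-\cN(\psi)+f_n,
\end{equation}
where
$$
W_n=W^0+(\zeta_n')^2+i\zeta_n'',\qquad
f_n=2i\zeta_n'\psi'+i\zeta_n''\psi+\sum_l(\beta_{l,n}^2-1)(\theta_l')^2\psi.
$$
Fix $a<a_1<a_2<a_0$. The sequence $W_n$ is bounded in $L^1(0,T;A_{a_0})$. The Duhamel integral $g_n$ of $f_n$ tends to zero in $C([0,T];A_{a_2})$. For the last term of $f_n$, this follows from the uniform continuity of $t\mapsto U(-t)((\theta_l')^2\psi)$.

\emph{Step~2. Solution of~\eqref{E:v} with $v(0)=0$.} Let $C$ be a Lipschitz constant of $\cN$ on the unit ball centered at $\psi(t)$, valid for all $t$ and all widths at most $a_0$. Set
$$
b=\|\zeta_n'\|_{a_0},\quad c=C+\|W_n\|_{a_0},\quad
a(t)=a_1-8\int_0^tb,\quad\omega(t)=\exp\Big(-4\int_0^tc\Big).
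$$
For large $n$, we have $a(t)\ge a$, and $\omega$ is bounded below independently of $n$. Consider the norm
$$
\|v\|_*=\sup_t\omega\|v\|_{a(t)}+\int_0^T\omega\big(8b\|v'\|_{a(t)}+4c\|v\|_{a(t)}\big)\,\dd t.
$$
If $v$ is the Duhamel integral of $F$, differentiating $\omega e^{a(t)|k|}|\hat v(t,k)|$ and summing over $k$ gives $\|v\|_*\le2\int_0^T\omega\|F\|_{a(t)}\,\dd t$. Hence the Duhamel map of~\eqref{E:v} has Lipschitz constant at most $1/2$ on a fixed small ball. Its value at zero is $g_n$, and $\|g_n\|_*\to0$. It therefore has a fixed point with $\|v(T)\|_a\to0$. Since $\zeta_n$ vanishes at $0$ and $T$, the proof is complete.
\end{proof}

\subsection{Acceleration of the free evolution}

For entire periodic functions $\psi,\chi$, we write $\psi\rightsquigarrow\chi$ if, for all $a,T,\e>0$, there are $N$ and $W\in L^1(0,T;\HH_N)$ with $\|P_W\psi-\chi\|_a<\e$. This relation is transitive because propagators are bounded on $A_a$.

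\begin{proposition}\label{P:acc}
We have $\psi\rightsquigarrow U(t_*)\psi$ for every entire $\psi$ and every $t_*\in\R$.
\end{proposition}

The proof uses the strong curvature of a Bloch band near its edge, which is the principle of dispersion management for matter waves~\cite{Eie03}. On $\R^d$, time is accelerated by dilations in~\cite{BPex}.

\begin{proof}
Fix $a$ and $T$. Choose a nonzero real Gevrey function $g_0\in C_c^\infty(0,T)$ with
\begin{equation}\label{E:g0}
\sum_{l\ge1}(l!)^{-4/3}\|g_0^{(l)}\|_{L^1}\le1/100.
\end{equation}
For small $\theta>0$, $b\in[0,1]$, and a large integer $K$, set
$$
g=b\theta g_0,\qquad\xi_0=\tfrac12-\theta,\qquad W=2K^2g(t)\cos(Kx-2\xi_0K^2t).
$$
The solution of~\eqref{E:lin} starting from $e^{inx}$ is $e^{i\xi_0^2K^2t}\sum_jy_j(t)e^{i(n+jK)(x-2\xi_0Kt)}$, where $y_j(0)=\delta_{j0}$ and
$$
i\dot y=K^2H(t,\xi)y,\qquad(Hy)_j=(j-\xi)^2y_j+g(t)(y_{j-1}+y_{j+1}),\qquad\xi=\xi_0-n/K.
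$$

\emph{Step~1. The component $j=0$.} Let $\lambda(t,\xi)$ be the lowest eigenvalue of $H(t,\xi)$, and put $\Lambda(\xi)=\int_0^T\lambda(t,\xi)\,\dd t$. Write $\xi=\frac12-\theta\zeta$ with $\zeta$ near $1$. Analytic perturbation theory for the double eigenvalue $1/4$ of $(j-\frac12)^2$ shows that $\lambda$ is simple and
$$
\lambda=\tfrac14-\theta\sqrt{\zeta^2+b^2g_0^2}+O(\theta^2),
$$
with a remainder holomorphic in $\zeta$. Therefore
$$
\Lambda''(\xi_0)=-\frac1\theta\int_0^T\frac{b^2g_0^2}{(1+b^2g_0^2)^{3/2}}\,\dd t+O(1).
$$
By continuity in $b$, we can fix a small $\theta$ and then $b$ so that $\Lambda''(\xi_0)/2\equiv t_*$ modulo $2\pi$.

For fixed $n$, the adiabatic theorem for a simple isolated eigenvalue~\cite{Kat50} gives $y_0(T)=e^{-iK^2\Lambda(\xi)}+O(K^{-2})$. There is no geometric phase, since the eigenvector is a real function of $g$ and $g(0)=g(T)=0$. We expand $\Lambda(\xi_0-n/K)$ to second order. The coefficient of $e^{inx}$ in $P_We^{inx}$ is then
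\begin{equation}\label{E:phase}
e^{i\Theta_K}e^{inKc}e^{-in^2t_*}+o(1),\qquad K\to\infty,
\end{equation}
where $\Theta_K\in\R$ is independent of $n$, and $c\in\R$ is independent of $n$ and $K$.

\emph{Step~2. The components $j\ne0$.} Put $E_j=K^2j(j-2\xi)$. We claim that, for every $n$,
\begin{equation}\label{E:leak}
|y_j(T)|\le3\exp(-|E_j|^{3/4}/3)\qquad\text{if }|E_j|\ge\theta K^2.
\end{equation}
Let $z=e^{iK^2\xi^2t}y$. Its derivatives vanish at $t=0$, and $z_j^{(l)}(T)=(-iE_j)^lz_j(T)$. Take the weights $m_l$ associated with $\mu_l=\min\{l^{-1/3},\delta\}$, so that $m_l\le\delta(l!)^{-1/3}$ for $l\ge1$. Differentiate the equation for $z$ and use the unitarity of its propagator. Gronwall's inequality and~\eqref{E:g0} give
$$
\sum_{l\ge0}\frac{m_l}{l!}\|z^{(l)}(T)\|_{\ell^2}
\le\exp\Big(2K^2\sum_{l\ge1}\frac{m_l}{l!}\|g^{(l)}\|_{L^1}\Big)\le e^{\delta\theta K^2/50}.
$$
Choose $\delta=|E_j|^{-1/4}$ and keep only the term $l=\lfloor|E_j|^{3/4}/e\rfloor$. Then $m_l=\delta^l$ and $m_l|E_j|^l/l!\ge e^l$. Since $1/e-1/50>1/3$, we obtain~\eqref{E:leak}.

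\emph{Step~3. Summation.} If $|n|\le\theta K/2$, then $|E_j|\ge\theta K^2j^2$ for all $j$. By~\eqref{E:leak}, $\sum_{j\ne0}e^{aK|j|}|y_j(T)|\to0$, uniformly for these $n$. For arbitrary $n$, we have $|E_j|\ge K^2j^2/2$ when $|j|\ge4|\xi|+1$, and $|y_j|\le1$ for the other $j$. Hence $\|P_We^{inx}\|_a\le e^{C(K+|n|)}$. Since $\psi$ is entire, the contribution of its modes $|n|>\theta K/2$ tends to zero. Add a constant to $W$ to remove $\Theta_K$, and let $K\to\infty$ along a sequence with $e^{iKc}\to1$. By~\eqref{E:phase} and dominated convergence, $P_W\psi\to U(t_*)\psi$ in $A_a$.
\end{proof}

\begin{proposition}\label{P:linapprox}
For any $\psi_0\in C^\omega\cap\bS$ and $T>0$, there is $a_0>0$ such that $\psi_0\in A_{a_0}$ and the states $P_W\psi_0$, $W\in L^1(0,T;A_{a_0})$, are dense in $A_{a_0}\cap\bS$.
\end{proposition}

\begin{proof}
Adding short pulses at the ends of the time interval shows that, for real $\theta_1,\theta_2\in A_a$, the operator $e^{i\theta_2}P_We^{i\theta_1}$ is a strong limit in $A_a$ of propagators over the same interval. With Proposition~\ref{P:acc}, this gives $\psi\rightsquigarrow e^{i\theta}\psi$ for entire $\psi$ and $\theta\in\HH_N$.

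\emph{Step~1. Trigonometric polynomials.} We use resonant averaging, as in~\cite{Cha12}. Let $\mathfrak g$ be the set of operators $B$, bounded on every $A_a$, such that $\psi\rightsquigarrow e^{isB}\psi$ for all entire $\psi$ and all $s\in\R$. By the Lie product formula, $\mathfrak g$ is a real vector space. It contains the limit of any of its sequences that converges strongly in every $A_a$. It also contains $U(-t)\theta U(t)$ for $\theta\in\HH_N$. Taking Riemann sums, we see that for $n\ne m$ and $c\in\C$ it contains
$$
\frac1{2\pi}\int_0^{2\pi}U(-t)\,2\Real\big(ce^{i(n-m)x-i(n^2-m^2)t}\big)\,U(t)\,\dd t.
$$
This operator sends $e^{imx}$ to $ce^{inx}$, $e^{inx}$ to $\bar ce^{imx}$, and all other exponentials to zero. Such operators generate the special unitary group of the span of any finite set of exponentials. Hence $\psi\rightsquigarrow\chi$ for all trigonometric polynomials $\psi,\chi\in\bS$.

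\emph{Step~2. From $\psi_0$ to a plane wave.} By Lemma~\ref{L:zeros}, there are $\tau<T/2$ and a real trigonometric polynomial $\theta_0$ such that $f=U(\tau)(e^{i\theta_0}\psi_0)$ has no zeros. Let $n$ be its winding number. For $0\le t\le\tau$, set
$$
r=\Big(1-\frac t\tau\Big)|f|^2+\frac t{2\pi\tau},\qquad
\theta(t,x)=\int_0^x\frac1{r(t,y)}\Big(c(t)-\frac12\int_0^y\partial_tr\Big)\dd y,
$$
where $c(t)$ is determined by $\theta(t,2\pi)=2\pi n$. Then $\partial_tr+2(r\theta')'=0$. So $\sqrt re^{i\theta}$ is a periodic solution of~\eqref{E:lin} with the real periodic potential
$$
W=(\sqrt r)''/\sqrt r-\partial_t\theta-(\theta')^2.
$$
Its initial and final values differ from $f$ and $e^{inx}/\sqrt{2\pi}$ by periodic analytic phases. All these functions lie in $A_{a_0}$, uniformly in $t$, for some $a_0>0$. Thus we can approximate the plane wave in $A_{a_0}$ at time $2\tau$. We apply Step~1 in the remaining time.
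\end{proof}

\subsection{Proof of Theorem~\ref{T:approx}}

Let $a_0$ be given by Proposition~\ref{P:linapprox} for the time $T/2$. By the proof above, it also serves for all larger times. Choose $\tau\in(0,T/2)$ so that $\chi(t)=U(t-\tau)\chi$ has no real zeros for $t\in[0,\tau]$. We claim that the vectors
\begin{equation}\label{E:tangent}
c\chi-i\int_0^\tau U(\tau-t)\big(W(t)\chi(t)\big)\,\dd t,\qquad c\in\R,\quad W\in\bigcup_NC^\infty([0,\tau];\HH_N),
\end{equation}
are dense in the real Hilbert space $L^2$. Let $f$ be orthogonal to them. Varying $W$ gives $U(t-\tau)f=h\chi(t)$ with a real function $h(t,x)$. Multiply the free equation for $h\chi(t)$ by $\overline{\chi(t)}$ and take the real part. We get $(|\chi(t)|^2h')'=0$ in the sense of distributions. Since $h'$ has zero mean in $x$, it vanishes. Thus $f$ is a real multiple of $\chi$, and so $f=0$.

It follows that $\Pi$ has a right inverse $\iota$ such that $\iota\alpha$ has the form~\eqref{E:tangent}, with $(c_\alpha,W_\alpha)$ linear in $\alpha$. In $A_a$, we have
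$$
(1+c_\alpha)P_{W_\alpha}\chi(0)=\chi+\iota\alpha+O(|\alpha|^2).
$$
For small $R$, the remainder is at most $\eta R/2$. By Proposition~\ref{P:linapprox}, there is $W\in L^1(0,T-\tau;A_{a_0})$ with $P_W\psi_0$ as close to $\chi(0)$ in $A_a$ as we wish. Apply Proposition~\ref{P:AS} to the initial states $(1+c_\alpha)\psi_0$ and the concatenations of $W$ and $W_\alpha$. The resulting final states $\Gamma(\alpha)$ satisfy~\eqref{E:Gamma}. If $\Gamma(\alpha)$ has mass one, then $c_\alpha=0$. \qed

\section{A steady state with complex singularities}\label{S:3}

From now on, $\kappa\ne0$ and $\ell=1/p$.

\subsection{The steady state}

A \emph{steady state} is a function $\varphi$ with some twist $\gamma$ and no real zeros, such that
\begin{equation}\label{E:steady}
\varphi''=q\varphi,\qquad q=W_*+\kappa r^p,\qquad r=\varphi\tilde\varphi,
\end{equation}
for some $W_*\in\HH_1$. By~\eqref{E:Gal}, it corresponds to a travelling wave on $\T$. The current $J=\Imag(\bar\varphi\varphi')$ is constant, and
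\begin{equation}\label{E:third}
r'''=4qr'+2q'r,\qquad2rr''-(r')^2-4qr^2=4J^2.
\end{equation}
Conversely, the left-hand side of the second identity is a first integral of the first equation. A positive periodic solution with $J^2>0$ gives the steady state $\varphi=\sqrt r\exp(iJ\int_0^xr^{-1})$.

Let $\Sigma_\varrho=\{X\in\C:0<|X|<\varrho,\ |\arg(iX)|<3\pi/4\}$.

\begin{definition}\label{D:standard}
The continuation of $r$ from below has a \emph{standard singularity} at $z_*$ if there is a holomorphic function $Z$ on some $\Sigma_\varrho$ with $Z(0):=\lim_{X\to0}Z(X)=z_*$ and
$$
Z'(X)=1+O(X^2),\qquad r(Z(X))=bX^{-2\ell},\qquad\kappa b^p=\ell(\ell+1).
$$
\end{definition}

If $|Z'-1|\le1/10$ on $\Sigma_\varrho$, then $Z$ is injective and
\begin{equation}\label{E:sector}
Z(\Sigma_\varrho)\supset\{Z(0)+\zeta:0<|\zeta|<\varrho/2,\ |\arg(i\zeta)|<2\pi/3\}.
\end{equation}
Indeed, two points of $\Sigma_\varrho$ are joined in it by a path of length at most twice their distance, and $Z(X)=Z(0)+\zeta$ is solved by contraction in the disk $|X-\zeta|\le|\zeta|/5$.

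Put $h=r'/r$ and $j=2iJ/r$, so that $2\varphi'/\varphi=h+j$ and $2\tilde\varphi'/\tilde\varphi=h-j$. As $\zeta=z-z_*\to0$ in the sector~\eqref{E:sector},
\begin{equation}\label{E:asym}
\begin{gathered}
h=-2\ell\zeta^{-1}+O(\zeta),\qquad j=O(|\zeta|^{2\ell}),\qquad\kappa r^p=\ell(\ell+1)\zeta^{-2}+O(1),\\
\varphi\sim b_+(z_*)\zeta^{-\ell},\qquad\tilde\varphi\sim b_-(z_*)\zeta^{-\ell},\qquad b_\pm(z_*)\ne0.
\end{gathered}
\end{equation}
By Cauchy's estimates, such expansions can be differentiated in smaller sectors.

\begin{proposition}\label{P:wave}
For any $a_0>0$, there are $\rho\in(0,a_0)$, $x_1\in[0,\pi/2)$, and a steady state $\varphi=\varphi^\sharp$ of mass one, with $W_*$ even and $2\gamma\notin\Z$, such that the following holds. The function $r$ has a standard singularity at each point of
$$
\cZ=\{x_1+i\rho,\,-x_1+i\rho\},
$$
and it is holomorphic near every point of the strip $0\le\Imag z\le\rho$ outside $\cZ+2\pi\Z$.
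\end{proposition}

This is proved in Appendix~\ref{S:A}. We fix such a state with $\rho<1$ and allow constants to depend on it. By the linear equation~\eqref{E:steady}, $\varphi$ and $\tilde\varphi$ are holomorphic wherever $r$ is. Since $\varphi(-z)=\tilde\varphi(z)$, the lower half of the strip has the same structure, with singularities at $-\cZ$.

\subsection{The linearized equation}

We work with pairs $v=(v^+,v^-)$ of twists $\gamma$ and $-\gamma$, and set $v^*=(\widetilde{v^-},\widetilde{v^+})$. A pair is \emph{real} if $v^*=v$, and we then identify it with $v^+$. Put $\varphi^+=\varphi$ and $\varphi^-=\tilde\varphi$. For $\psi=\varphi+v$ and $W=W_*+w$, equation~\eqref{E:NLS} becomes
\begin{equation}\label{E:pert}
i\partial_tv=Lv+B_w+\cM(v,w),\qquad B_w=(w\varphi^+,-w\varphi^-),
\end{equation}
where
$$
(Lv)^\pm=\pm\big[(-\partial_x^2+q)v^\pm+p\kappa r^{p-1}\varphi^\pm(\varphi^-v^++\varphi^+v^-)\big].
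$$
Here $\cM$ is a polynomial in $v^\pm,w,\varphi^\pm$ whose terms have degree at least two in $(v,w)$. We have $(Lv)^*=-Lv^*$, and $L$ is antisymmetric for the bilinear form
$$
[v,f]=\frac1{2\pi}\int_0^{2\pi}(v^+f^--v^-f^+)\,\dd x.
$$
Write $L=L_0+P$ with $L_0=\operatorname{diag}(-\partial_x^2,\partial_x^2)$. By~\eqref{E:asym}, on one period of a line $|\Imag z|=\rho-d$ the matrix $P$ satisfies
\begin{equation}\label{E:P}
\|P\|_{L^\infty}\le Cd^{-2},\qquad\|P\|_{L^1}\le Cd^{-1},\qquad0<d\le\rho.
\end{equation}

The eigenvalues of $L_0$ are $\pm k^2$, $k\in\gamma+\Z$. As $2\gamma\notin\Z$, the numbers $|k|$ are uniformly separated, so the gaps around $\pm k^2$ are at least $c|k|$. Hence, for large $|k|$, the operator $L$ has a simple eigenvalue $\omega_k=k^2+O(1)$. Its eigenvector $\Phi_k$ solves a linear ODE and is holomorphic for $|\Imag z|<\rho$. We normalize it by $\widehat{\Phi_k^+}(k)=1$.

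\begin{lemma}\label{L:eigen}
There is $C_0$ such that, if $|\Imag z|=\rho-d$ and $|k|d\ge C_0$, then
$$
|e^{-ikz}\Phi_k(z)-(1,0)|\le\frac{C_0}{|k|d}.
$$
\end{lemma}

\begin{proof}
On this line, $(L_0-k^2)\Phi_k=(\omega_k-k^2-P)\Phi_k$. On the complement of the mode $(e^{ikx},0)$, the inverse of $L_0-k^2$ is a convolution with a kernel bounded by $C/|k|$. For the second component, this is clear. For the first, the kernel is a constant multiple of
$$
\frac1{2k}\sum_{k'\ne k}e^{ik'x}\Big(\frac1{k'-k}-\frac1{k'+k}\Big),
$$
and the functions $\sum_{n\ne0}e^{inx}/n$ and $\sum_ne^{inx}/(n+2\gamma)$ are bounded. By~\eqref{E:P}, we obtain $\|\Phi_k-(e^{ikz},0)\|_{L^\infty}\le C(|k|d)^{-1}\|\Phi_k\|_{L^\infty}$ on the line, and the lemma follows.
\end{proof}

In particular, $[\Phi_k,\Phi_k^*]\to1$. Since $L\Phi_k^*=-\bar\omega_k\Phi_k^*$, antisymmetry shows that $\omega_k$ is real for large $|k|$. We define
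$$
c_k(v)=[v,\Phi_k^*]/[\Phi_k,\Phi_k^*],\qquad\text{so that}\quad c_k(Lv)=\omega_kc_k(v).
$$

\subsection{The coupling coefficients}

\begin{proposition}\label{P:coupling}
There is $C$ such that, for every sufficiently large $|k|$, some $Q_k\in\{\cos x,\sin x\}$ satisfies
$$
|c_k(B_{Q_k})|\ge|k|^{-C}e^{-\rho|k|}.
$$
\end{proposition}

The integral defining $c_k(B_Q)$ is governed by the region at distance $1/|k|$ from the singularities, where Lemma~\ref{L:eigen} gives no information. We therefore replace $B_Q$ by $L^mB_Q$. This raises the order of the singularity and moves the main contribution to a region where the lemma applies.

\begin{proof}
\emph{Step~1. The singularities of $L^mB_Q$.} Near $z_*\in\cZ$, write $v^\pm=\varphi^\pm(f\pm g)$. In these coordinates, $B_Q=(0,Q)$ and
\begin{equation}\label{E:Lfg}
L(f,g)=\big(-g''-hg'-jf',\ -f''-hf'+2p\kappa r^pf-jg'\big).
\end{equation}
Equation~\eqref{E:steady} gives $j'=-hj$ and $2h'+h^2+j^2=4q$, hence $h''+hh'-hj^2=2q'$. Using these identities, we find
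\begin{equation}\label{E:L2B}
\begin{aligned}
LB_Q&=(-Q''-hQ',\ -jQ'),\\
L^2B_Q&=\big(2jQ''',\ (4-2p)\kappa r^pQ''+2hQ'''+Q''''+4W_*Q''+2W_*'Q'\big).
\end{aligned}
\end{equation}
Take $Q=e^{\pm ix}$. Let $n_1=2$ if $p\ne2$ and $n_1=3$ if $p=2$. By~\eqref{E:asym}, the leading term of $L^2B_Q$ is a nonzero constant times $Q^{(n_1)}(z_*)(0,\zeta^{n_1-4})$. On leading terms, \eqref{E:Lfg} acts by
$$
(0,\zeta^{-n})\mapsto-n(n+2\ell+1)(\zeta^{-n-2},0),\qquad
(\zeta^{-n},0)\mapsto-(n-1)(n+2\ell+2)(0,\zeta^{-n-2}).
$$
We use the first rule with $n\ge1$ and the second with $n\ge3$, so no factor vanishes. Returning to the components $v^\pm$, we obtain, for even $m\ge2$,
\begin{equation}\label{E:LmB}
L^mB_Q=C_mQ^{(n_1)}(z_*)\zeta^{-N}\big((b_+(z_*),-b_-(z_*))+o(1)\big),\qquad N=2m-n_1+\ell,
\end{equation}
where $C_m\ne0$ depends only on $m$ and $p$.

\emph{Step~2. The integral.} Fix a large even $m$ and let $k\to-\infty$. Compute $[L^mB_Q,\Phi_k^*]$ on the line $\Imag z=\rho-N/|k|$. There $|e^{-ikz}|=e^{N-\rho|k|}$, and Lemma~\ref{L:eigen} gives $\Phi_k^*=e^{-ikz}((0,1)+O(1/N))$, with a constant independent of $m$. Near each $z_*$, substitute $z=z_*+\zeta/|k|$ and use~\eqref{E:LmB} and dominated convergence. The rest of the line contributes $O_m(e^{-\rho|k|})$. The formulas of Hankel and Stirling give
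$$
\int_{\Imag\zeta=-N}(i\zeta)^{-N}e^{i\zeta}\,\dd\zeta=\frac{2\pi}{\Gamma(N)},\qquad
e^N\int_{\Imag\zeta=-N}|\zeta|^{-N}\,|\dd\zeta|\le Ce^NN^{1/2-N}\le\frac{C}{\Gamma(N)},
$$
where $\Gamma$ is Euler's function. Consequently, with some $C_m'\ne0$,
\begin{equation}\label{E:ck}
\omega_k^mc_k(B_Q)=C_m'|k|^{N-1}e^{-\rho|k|}\Big(\sum_{z_*\in\cZ}b_+(z_*)e^{-ik\Real z_*}Q^{(n_1)}(z_*)+O(1/N)+o(1)\Big).
\end{equation}

If $\cZ$ has two points, the matrix with rows $(e^{iz_*})_{z_*\in\cZ}$ and $(e^{-iz_*})_{z_*\in\cZ}$ has determinant $\pm2i\sin2x_1\ne0$. Thus, for each $k$, one of the choices $Q=e^{\pm ix}$ makes the modulus of the sum in~\eqref{E:ck} larger than a positive constant independent of $k$ and $m$. This also holds if $\cZ$ has one point. We fix $m$ so that the term $O(1/N)$ is less than half of that constant. The assertion follows by linearity in $Q$. For $k\to+\infty$, we argue in the same way at the singularities $-\cZ$.
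\end{proof}

\section{Exact controllability}\label{S:4}

Let $\cI=\{k\in\gamma+\Z:|k|>k_0\}$, where $k_0$ is so large that the conclusions of Section~\ref{S:3} hold on $\cI$ and each $\omega_k$ is at distance at least $1$ from the rest of the spectrum. Let $\Pi_0$ be the Riesz projection for the finitely many eigenvalues other than $\pm\omega_k$, $k\in\cI$. Let $E$ be the space of real pairs in its range, with any norm $|\cdot|$. We make no claim about the controllability of these modes.

Every real $v\in L^2$ has the expansion
\begin{equation}\label{E:expansion}
v=\Pi_0v+\sum_{k\in\cI}\big(c_k(v)\Phi_k+\overline{c_k(v)}\Phi_k^*\big).
\end{equation}
Indeed, if $R$ is the midpoint of a large spectral gap of $L_0$ of length $g$, the resolvents of $L$ and $L_0$ at $\pm R+iy$ differ by $O((g^2+y^2)^{-1})$. Their Riesz projections for $|\Real\omega|<R$ therefore differ by $O(1/g)$.

In Sections~\ref{SS:moment}--\ref{SS:local}, we take $T\le1$. This is no restriction, since the control $W_*$ keeps the solution at $\varphi$.

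\subsection{The moment problem}\label{SS:moment}

Let $Y_s$ be the Banach space of real pairs with finite norm
$$
|v|_s=|\Pi_0v|+\sum_{k\in\cI}e^{s|k|}|c_k(v)|.
$$
For $|t|\le1$, the operators $e^{-itL}$ are bounded on $Y_s$, uniformly in $s$. The \emph{linear jet} of $v$ is the jet of $e^{-itL}v$ at $t=0$. Its norm in $\cJ_{\sigma,a}$ is
$$
\langle v\rangle_{\sigma,a}=\sum_{n\ge0}\frac{\sigma^{2n}}{(2n)!}\|L^nv\|_a.
$$

\begin{lemma}\label{L:trade}
For $0<d\le\rho$, $0<\sigma\le1$, real $v$, and $k\in\cI$, we have, with $K_d=\exp(Cd^{-C})$,
$$
\langle v\rangle_{\sigma,\rho-d}\le K_d|v|_{\sigma+\rho},\qquad
|c_k(v)|\le K_de^{-(\sigma+\rho-d)|k|}\langle v\rangle_{\sigma,\rho-d}.
$$
\end{lemma}

\begin{proof}
We first show that
$$
\|\Phi_k\|_{\rho-d}\le K_de^{\rho|k|},\qquad|c_k(f)|\le K_de^{-(\rho-d)|k|}\|f\|_{\rho-d}.
$$
For $|k|\ge2C_0/d$, the first bound follows from Lemma~\ref{L:eigen} and~\eqref{E:Cauchy}. The second follows by moving the integral to $\Imag z=-(\rho-d)\sgn k$. For the other $k$, the second bound is trivial. The first then follows from~\eqref{E:P} and Gronwall's inequality for the eigenvalue equation along vertical segments. Applied to Jordan chains, the same argument gives $\|f\|_{\rho-d}\le K_d\|f\|_0$ on the range of $\Pi_0$. It remains to use~\eqref{E:expansion}, the identity $c_k(L^nv)=\omega_k^nc_k(v)$, and the fact that $\cosh(\sigma\sqrt{\omega_k})$ is comparable to $e^{\sigma|k|}$.
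\end{proof}

We write $\check g(\omega)=\int g(t)e^{i\omega t}\,\dd t$. The next lemma is a biorthogonal construction of Fattorini--Russell type~\cite{FR71}.

\begin{lemma}\label{L:moment}
For $k\in\cI$, there is a Gevrey function $g_k\in C_c^\infty(0,T)$ such that $\check g_k(\omega_k)=1$ and $\check g_k$ vanishes at every other eigenvalue of $L$, to the order of its algebraic multiplicity. Moreover,
$$
\sup_t\|\jet g_k(t)\|_{\sigma,0}\le\exp(CT^{-C})e^{\sigma|k|},\qquad0<\sigma\le1.
$$
\end{lemma}

\begin{proof}
Let $\lambda$ run over the other eigenvalues, with multiplicity. The number of those with $|\lambda-\omega_k|\le R$ is at most $C\sqrt R$, uniformly in $k$, and is zero for $R<1$. Hence the entire function
$$
F_k(\tau)=\prod_\lambda\Big(1-\frac\tau{\lambda-\omega_k}\Big)
$$
satisfies $|F_k(\tau)|\le e^{C\sqrt{|\tau|}}$. Take a Gevrey function $\beta\in C_c^\infty(0,1)$ of integral one, so that $|\check\beta(\tau)|\le Ce^{-c|\tau|^{4/5}}$ on $\R$. Define $g_k$ by $\check g_k(\omega_k+\tau)=F_k(\tau)\check\beta(T\tau)$. The Paley--Wiener theorem gives the support property, and the decay of $\check g_k$ shows that $g_k$ is Gevrey. By Fourier inversion, the norm of its jet is at most
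$$
Ce^{\sigma\sqrt{\omega_k}}\int_\R\exp\big(C|\tau|^{1/2}-c|T\tau|^{4/5}\big)\,\dd\tau,
$$
which gives the estimate.
\end{proof}

For $v\in Y_s$, $s>\rho$, define the control
\begin{equation}\label{E:wv}
w_v(t,x)=2\Real\sum_{k\in\cI}\frac{-ic_k(v)}{c_k(B_{Q_k})}\,g_k(t)Q_k(x).
\end{equation}
The spectrum of $L$, with multiplicities, is invariant under $\lambda\mapsto-\bar\lambda$. So the transform of $\bar g_k$ vanishes on all of it except at $-\omega_k$. By Duhamel's formula, the solution of the linear equation
\begin{equation}\label{E:lincontrol}
i\partial_tf=Lf+B_{w_v},\quad f(0)=v,\qquad\text{satisfies}\qquad f(T)=e^{-iTL}\Pi_0v.
\end{equation}

\subsection{Iteration near the steady state}

The space $Y_s$ is adapted to the linear equation, whose singularities do not move. To use it for the nonlinear equation, we switch the nonlinear terms on smoothly. Fix a Gevrey function $\vartheta:[-1,0]\to[0,1]$ equal to $0$ near $-1$ and to $1$ near $0$. For small real $v\in A_0$, let $\Xi(v)=f(0)$, where
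\begin{equation}\label{E:switch}
i\partial_tf=Lf+\vartheta(t)\cM(f,0),\qquad f(-1)=e^{iL}v.
\end{equation}
Then $\Xi$ is a local diffeomorphism of $A_0$, with $\Xi(0)=0$ and $D\Xi(0)=\mathrm{Id}$.

\begin{lemma}\label{L:step}
There is $C$ with the following property. Let $0<d\le\rho$, $\rho+4d\le s\le1$, and $K=\exp(C(dT)^{-C})$. If $K|v|_s\le1$, then the solution of~\eqref{E:NLS} starting from $\varphi+\Xi(v)$ with the control $W_*+w_v$ exists on $[0,T]$, and
$$
\psi(T)=\varphi+\Xi\big(e^{-iTL}\Pi_0v+\cR(v)\big),\qquad|\cR(v)|_{s-3d}\le K|v|_s^2.
$$
The map $\cR$ is continuous from this ball to $Y_{s-3d}$, and
$$
\|\psi(t)-\varphi\|_0+\|\jet w_v(t)\|_{s-\rho-d,0}\le K|v|_s,\qquad0\le t\le T.
$$
\end{lemma}

\begin{proof}
Let $\sigma=s-\rho-d$ and $\cJ=\cJ_{\sigma,\rho-d}$. In this proof, $K$ denotes any quantity of the form $\exp(C(dT)^{-C})$. By Lemma~\ref{L:trade}, the linear jet of $e^{iL}v$ has norm at most $K|v|_s$ in $\cJ$. By Proposition~\ref{P:coupling} and Lemma~\ref{L:moment}, the same is true of the jet of $w_v$.

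We perform three evolutions in succession: equation~\eqref{E:switch} from $-1$ to $0$, equation~\eqref{E:pert} with $w=w_v$ from $0$ to $T$, and equation~\eqref{E:switch} from $0$ back to $-1$. Near each junction, the equation is~\eqref{E:pert} with $w=0$, so the jets match. We can therefore compute all jets by the lifted equations in $\cJ$.

By~\eqref{E:Cauchy} and~\eqref{E:asym}, the coefficients of these equations have norms at most $Cd^{-C}$. Their linear parts thus have propagators of norm at most $K$. If $|v|_s\le1/K$, Gronwall's inequality shows that the lifted solutions exist, are bounded by $K|v|_s$, and depend continuously on $v$. It also shows that they differ by at most $K|v|_s^2$ from the solutions obtained by omitting $\cM$ in all three evolutions.

Since $\vartheta$ vanishes near $-1$, the last jet is a linear jet. By the definition of $\Xi$, it is that of $e^{iL}\Xi^{-1}(\psi(T)-\varphi)$. When $\cM$ is omitted, it is that of $e^{iL}e^{-iTL}\Pi_0v$, by~\eqref{E:lincontrol}. Hence $\langle e^{iL}\cR(v)\rangle_{\sigma,\rho-d}\le K|v|_s^2$. As $\sigma+\rho-d=s-2d$, the second estimate of Lemma~\ref{L:trade} gives the bound and the continuity in $Y_{s-3d}$.
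\end{proof}

We iterate this lemma on shrinking intervals, in the manner of~\cite{ACU22}; see also~\cite{Mar26}. The uncontrolled component is eliminated by the choice of the initial state.

\begin{proposition}\label{P:shoot}
Let $\rho<s\le1$ and $C_1\ge1$. The following holds for all sufficiently small $R>0$. If $G:\{\alpha\in E:|\alpha|\le R\}\to Y_s$ is continuous and
$$
|G(\alpha)|_s\le C_1R,\qquad|\Pi_0G(\alpha)-\alpha|\le R/2,
$$
then, for some $\alpha$, a smooth control steers $\varphi+\Xi(G(\alpha))$ exactly to $\varphi$ at time $T$.
\end{proposition}

\begin{proof}
For $n\ge0$, take $T_n$ and $d_n$ proportional to $(n+1)^{-2}$, with $\sum T_n=T$ and $4\sum d_n<\min\{\rho,s-\rho\}$. Put $s_0=s$ and $s_{n+1}=s_n-3d_n$. Let $\cR_n$ and $K_n\le\exp(C(n+1)^C)$ be given by Lemma~\ref{L:step} for $(s_n,d_n,T_n)$. Set $\e_n=(C_1R)^{(3/2)^n}$. For small $R$, we have $K_n\e_n^{1/4}\le1$ for all $n$.

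Let $\pi_n$ be the radial retraction of $Y_{s_n}$ onto its ball of radius $\e_n$. Define continuous functions of $\alpha$ by
$$
v_0=G(\alpha),\qquad v_{n+1}=e^{-iT_nL}\Pi_0v_n+\cR_n(\pi_nv_n).
$$
The last term has norm at most $\e_n^{7/4}$ in $Y_{s_{n+1}}$. With $t_n=T_0+\dots+T_{n-1}$, the sequence $e^{it_nL}\Pi_0v_n$ therefore converges uniformly to a continuous function $F(\alpha)\in E$, and
$$
|F(\alpha)-\alpha|\le R/2+C\e_0^{7/4}\le R.
$$
By Brouwer's theorem, $F(\alpha)=0$ for some $\alpha$. For this value, $|\Pi_0v_n|\le C\sum_{l\ge n}\e_l^{7/4}$. It follows that
$$
|v_n|_{s_n}\le C\e_{n-1}^{7/4}\le\e_n,\qquad n\ge1.
$$
Thus $\pi_nv_n=v_n$ for all $n$, and the concatenated controls give a solution with $\psi(t_n)=\varphi+\Xi(v_n)$. Since $K_n\e_n\to0$, this solution tends to $\varphi$ in $A_0$ as $t\to T$. The numbers $s_n-\rho-d_n$ have a positive lower bound, so $W-W_*$ tends to zero together with all its derivatives.
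\end{proof}

\subsection{Displacement of the singularities}

\begin{proposition}\label{P:hub}
There are $a>\rho$, a state $\chi\in A_a$ with no real zeros, and a Gevrey control $W$ on $[-T,T]$ such that the solution of~\eqref{E:NLS} with $\psi(0)=\chi$ satisfies $(\psi(t),W(t))=(\varphi,W_*)$ for $t$ near $T$.
\end{proposition}

\begin{proof}
For a pair $v$ with coordinates $(f,g)$ as in~\eqref{E:Lfg}, the first-order displacement of a singularity $z_*\in\cZ$ is
\begin{equation}\label{E:D}
D(v,z_*)=-\lim\frac{\varphi^-v^++\varphi^+v^-}{r'}=-\lim\frac{2f}h,
\end{equation}
where $z\to z_*$ vertically from below. Let $Q=\cos x$. We look for a real Gevrey function $w$ on $[0,2T]$, vanishing near $0$, such that the solution of
\begin{equation}\label{E:firstorder}
i\partial_tv=Lv+w(t)B_Q,\qquad v(0)=0,
\end{equation}
satisfies $\Imag D(v(T),z_*)>0$ on $\cZ$. By Lemma~\ref{L:B}, these limits exist. The same lemma shows that the control $W_*+\e wQ$, with small $\e>0$, then steers $\varphi$ to a state of width greater than $\rho$. This state is close to $\varphi$ on $\R$, so it has no real zeros. Time reversal~\eqref{E:rev} gives the proposition.

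\emph{Step~1. The control.} For large $\lambda>0$, put $v_\lambda=(i\lambda-L)^{-1}B_Q$. Fix $k\in\cI$. Let $\beta\not\equiv0$ be the real or the imaginary part of $\dot g_k+i\omega_kg_k$. Its transform vanishes on the whole spectrum of $L$, with multiplicities, so $\int\beta(t)e^{itL}\,\dd t=0$ by~\eqref{E:expansion}. Since $\check\beta$ is a nonzero entire function, there are arbitrarily large $\lambda$ with $\check\beta(i\lambda)\ne0$. For such $\lambda$, normalize $\beta$ so that $\check\beta(i\lambda)=1$, and set
$$
w(t)=\int_0^te^{\lambda(t-\tau)}\beta(\tau)\,\dd\tau.
$$
The solution of~\eqref{E:firstorder} is $w(t)v_\lambda-\int_0^t\beta(\tau)e^{-i(t-\tau)L}v_\lambda\,\dd\tau$. Hence $v(T)=e^{\lambda T}v_\lambda$.

\emph{Step~2. The displacement.} We have
$$
v_\lambda=(i\lambda)^{-1}B_Q-\lambda^{-2}(LB_Q+F),\qquad F=(i\lambda-L)^{-1}L^2B_Q.
$$
By~\eqref{E:L2B}, $D(B_Q,z_*)=0$ and $D(LB_Q,z_*)=2Q'(z_*)$. We show that $D(F,z_*)\to0$ as $\lambda\to\infty$.

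Consider the line $\Imag z=\rho-d$ with $d=C_2\lambda^{-1/2}$. The operators $(i\lambda-L_0)^{-1}$ and $\partial_x(i\lambda-L_0)^{-1}$ have norms $O(\lambda^{-1})$ and $O(\lambda^{-1/2})$ on $L^\infty$. By~\eqref{E:P}, the term $PF$ can be absorbed if the constant $C_2$ is large. Since $|L^2B_Q|\le Cd^{-\ell-2}$, we get $|F|+d|F'|\le Cd^{-\ell}$ on the line.

Let $(f,g)$ be the coordinates of $F$, and put $Y=(f,\zeta f',g,\zeta g')$. We have shown that $|Y|\le C$ at $\zeta=-id$. By~\eqref{E:asym}, \eqref{E:Lfg}, and~\eqref{E:L2B}, on the segment from $-id$ to $0$,
$$
\zeta Y'=\big(M_0+O(|\zeta|+\lambda|\zeta|^2)\big)Y+O(1),
$$
where $M_0$ is a constant matrix with the simple eigenvalues $-1$, $0$, $2\ell+1$, $2\ell+2$. The perturbation of $M_0$ has bounded integral with respect to $|\dd\zeta|/|\zeta|$, uniformly in $\lambda$. Gronwall's inequality gives $|Y|\le Cd/|\zeta|$, and so $|D(F,z_*)|\le Cd$. Thus
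$$
D(v_\lambda,z_*)=2\lambda^{-2}\big(\sin z_*+O(\lambda^{-1/2})\big).
$$
Since $\Imag\sin z_*=\cos x_1\sinh\rho>0$, it suffices to take $\lambda$ large.
\end{proof}

\subsection{Local exact controllability}\label{SS:local}

\begin{theorem}\label{T:local}
Let $\chi$ be given by Proposition~\ref{P:hub} for the time $T/2$, and let $a\in(\rho,1)$ be such that $\chi\in A_a$. There is a surjective real-linear map $\Pi:A_a\to E$, continuous for the $L^2$ norm, with the following property. For every linear right inverse $\iota$ of $\Pi$, there is $\eta>0$ such that, for all small $R$, every continuous map $\Gamma$ satisfying~\eqref{E:Gamma} takes a value that is steered exactly to $\varphi$ at time $T$ by a smooth control.
\end{theorem}

\begin{proof}
Let $W$ be the control of Proposition~\ref{P:hub}. For $f$ near $\chi$ in $A_a$, let $\psi$ be the solution with this control and $\psi(0)=f$. Define
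$$
\cT(f)=\Xi^{-1}(\psi(T/2)-\varphi),\qquad\text{so that}\quad\cT(\chi)=0.
$$
Fix $s\in(\rho,a)$. We claim that $\cT$ is smooth from a neighborhood of $\chi$ in $A_a$ to $Y_s$.

Continue $\psi$ to $[-\tau,0]$ by the equation
$$
i\partial_t\psi=-\psi''+\vartheta(t/\tau)\big(W\psi+\cN(\psi)\big).
$$
For small $\tau$, the state $\psi(-\tau)\in A_a$ is defined and depends smoothly on $f$. Near $-\tau$, the equation is free. Therefore $\jet\psi(-\tau)$ is linear in $\psi(-\tau)$, and
$$
\|\jet\psi(-\tau)\|_{a,0}=\sum_{n\ge0}\frac{a^{2n}}{(2n)!}\|\partial_x^{2n}\psi(-\tau)\|_0\le\|\psi(-\tau)\|_a.
$$
Apply Lemma~\ref{L:jet} in $\cJ_{a,0}$ on $[-\tau,T/2]$ to the solution with $f=\chi$. By smooth dependence for the lifted equation, $\jet(\psi-\varphi)(T/2)\in\cJ_{a,0}$ is a smooth function of $f$ near $\chi$, and it vanishes at $f=\chi$. Now solve the lift of~\eqref{E:switch} backwards. We find that the linear jet of $e^{iL}\cT(f)$ is a smooth function of $f$ with values in $\cJ_{a,0}$. Linear jets form a closed subspace. On it, the map to the constant term is bounded into $Y_s$, by Lemma~\ref{L:trade} with $d=\rho$. This proves the claim.

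The derivative $D\cT(\chi)$ is the propagator of the linearized equation, and it extends to an isomorphism of $L^2$. Hence $\Pi=\Pi_0D\cT(\chi)$ is surjective and continuous for the $L^2$ norm. If $\Gamma$ satisfies~\eqref{E:Gamma}, then
$$
|\cT(\Gamma(\alpha))-D\cT(\chi)\iota\alpha|_s\le C(\eta R+R^2).
$$
For small $\eta$ and $R$, Proposition~\ref{P:shoot} applies to $G=\cT\circ\Gamma$ on the remaining interval of length $T/2$.
\end{proof}

\subsection{Global exact controllability}

\begin{proof}[Proof of Theorem~\ref{T:A}]
Let $a_0<1$ be a width for which Theorem~\ref{T:approx} holds at time $T/4$ for both $\psi_0$ and $\psi_1^\sharp$. By symmetry, it then holds for their translates, multiplied by constant phases. Let $\varphi$ be given by Proposition~\ref{P:wave}, with $\rho<a_0$ and twist $\gamma$.

Take $\chi$ and $\Pi$ from Theorem~\ref{T:local} for the time $\min\{1,T/4\}$, with $a\in(\rho,a_0)$. Theorem~\ref{T:approx} provides $\iota$ and, for the corresponding $\eta$ and a small $R$, a map $\Gamma$. Some $\Gamma(\alpha)$ is steered exactly to $\varphi$. It has mass one by conservation of mass, so it is reached from $e^{i\gamma x}\psi_0$. Thus $e^{i\gamma x}\psi_0$ is steered to $\varphi$ at time $T/2$.

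Put $\Psi_1=e^{i\gamma x-i\gamma^2T}\psi_1(x-2\gamma T)$. Then $\Psi_1^\sharp=e^{i\gamma x+i\gamma^2T}\psi_1^\sharp(x+2\gamma T)$, and the same argument steers $\Psi_1^\sharp$ to $\varphi$ at time $T/2$. Since $\varphi^\sharp=\varphi$, time reversal~\eqref{E:rev} steers $\varphi$ to $\Psi_1$. We concatenate the two trajectories and undo~\eqref{E:Gal}. The result is a solution in $C([0,T];A_0)$ from $\psi_0$ to $\psi_1$, with a piecewise smooth control. It belongs to $C([0,T];H^1)$ by persistence of regularity.
\end{proof}

Theorem~\ref{T:B} follows from Theorem~\ref{T:A} and Proposition~\ref{P:persist}.

\appendix
\section{Construction of the steady state}\label{S:A}

We first show that standard singularities are stable. Expansions at movable singularities are classical in Painlev\'e analysis~\cite{WTC83} and Fuchsian reduction~\cite{Kic07}. Here and in Appendix~\ref{S:B}, we take $X$ as the independent variable and need only the leading term.

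\begin{lemma}\label{L:A}
Let $r$ solve $r'''=4qr'+2q'r$ with $q=V+\kappa r^p$, where $V$ is holomorphic near $z_*$, and suppose that $r$ has a standard singularity at $z_*$. Let $\varrho$ be small and $X_1=-i\varrho/3$. Then every solution with nearby $V$ and nearby Cauchy data at $Z(X_1)$ has a standard singularity, with a function $Z$ defined on $\Sigma_\varrho$. The functions $Z$ and $Z'$ depend holomorphically, in the uniform norm, on $V$ and on the Cauchy data.
\end{lemma}

\begin{proof}
The first integral $J^2$ in~\eqref{E:third} is a holomorphic function of the data. Substituting $r=bX^{-2\ell}$ in it gives
$$
X''=(\ell+1)\frac{(X')^2-1}X-pX\big(V+J^2b^{-2}X^{4\ell}\big).
$$
For the inverse function $z=Z(X)$ and $y=(X')^2-1$, this becomes
$$
\partial_XZ=(1+y)^{-1/2},\qquad X\partial_Xy=(2\ell+2)y-2pX^2\big(V(Z)+J^2b^{-2}X^{4\ell}\big).
$$
The values $Z(X_1)$ and $y(X_1)$ are holomorphic functions of the data, and $y(X_1)=O(\varrho^2)$ for the given solution. Integrate from $X_1$ along straight segments in the variable $\log X$. The second equation takes the form
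$$
y(X)=\Big(\frac X{X_1}\Big)^{2\ell+2}y(X_1)-2p\int_{X_1}^X\Big(\frac XY\Big)^{2\ell+2}Y\big(V(Z(Y))+J^2b^{-2}Y^{4\ell}\big)\,\dd Y.
$$
The integral is $O(|X|^2)$, and the paths have length $O(\varrho)$. For small $\varrho$, the two integral equations define a contraction on the holomorphic pairs $(Z,y)$ in a fixed uniform neighborhood of $(z_*,0)$. The fixed point depends holomorphically on the data and satisfies $y=O(X^2)$.
\end{proof}

Together with~\eqref{E:sector} and continuous dependence at regular points, the lemma has the following consequence. Suppose that a solution is holomorphic near a closed rectangle, except for finitely many standard singularities inside its upper side. Then nearby solutions have nearby standard singularities $z_*$, whose positions are holomorphic functions of the data. They are holomorphic in a fixed neighborhood of the rectangle, with the upward cones $|\arg(-i(z-z_*))|\le\pi/3$ removed.

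\begin{proof}[Proof of Proposition~\ref{P:wave}]
We start from a wave of period $2\pi/M$ and exponentially small amplitude. It has many singularities at the lowest height, and a weak potential $\cos x$ will select at most two of them. The notation below is local to this proof. We fix $\sigma\in(0,a_0)$, and $o(1)$ refers to the limit $M\to\infty$ through integers.

\emph{Step~1. Scaling.} Put
$$
\nu=\frac1M,\quad\xi=Mx,\quad\varsigma=\sgn\kappa,\quad
\epsilon=\frac1{2\pi}\Big(\frac{4|\kappa|}{(p+1)M^2}\Big)^{1/p},\quad
r=\frac{\epsilon+s(\xi)}{2\pi\epsilon}.
$$
For real parameters $m$ and $A$, take $W_*=M^2V$ with
$$
V=-\frac m4-\frac{(p+1)(p+2)}8\varsigma\epsilon^p+A\cos\nu\xi.
$$
In the variable $\xi$, the function $\epsilon+s$ must solve the equation of Lemma~\ref{L:A} with $\kappa$ replaced by $\varsigma(p+1)/4$. With a dot for $\partial_\xi$, this reads
\begin{equation}\label{E:s}
\partial_\xi\big(\ddot s+ms-N(s)\big)=4A\cos(\nu\xi)\dot s-2A\nu\sin(\nu\xi)(\epsilon+s),
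\end{equation}
where
$$
N(s)=\frac{p+2}2\varsigma\big[(\epsilon+s)^{p+1}-\epsilon^{p+1}-(p+1)\epsilon^ps\big]=O(s^2).
$$
We seek a real, even, $2\pi M$-periodic solution with zero mean. The last condition says that the mass is one.

\emph{Step~2. The solution for $A=0$.} Let $G(s)=1-2s^{-2}\int_0^sN$. Define $S(w)=w+O(w^2)$ near $0$ by
\begin{equation}\label{E:S}
\log w=\log S+\int_0^S\big(G(s)^{-1/2}-1\big)\frac{\dd s}s.
\end{equation}
Then $wS'=S\sqrt{G(S)}$, so $S(ce^{\pm i\xi})$ solves $\ddot s+s=N(s)$. Fix a small $w_0>0$, independent of $M$, and set $H=\sigma M$ and $\delta=w_0e^{-H}$. We look for $s=2\delta\cos\xi+s^\perp$, where $s^\perp$ is real and even and has only integer frequencies $|n|\ge2$. The equations are
$$
\hat s(n)=\frac{\widehat{N(s)}(n)}{m-n^2}\quad(|n|\ge2),\qquad m=1+\delta^{-1}\widehat{N(s)}(1).
$$
We have $\|2\delta\cos\xi\|_H=2w_0$ and $w_0\delta^{-1}|\hat f(1)|\le\|f\|_H$. Hence these equations define a contraction for the norm $\|s^\perp\|_H+w_0|m-1|$ on a ball of radius $Cw_0^2$.

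Let $S_\pm=S(\delta e^{\pm i\xi})$. The function $N(S_++S_-)-N(S_+)-N(S_-)$ is a polynomial multiple of $S_+S_-$, and $\|S_+S_-\|_H\le C\delta^2$. Therefore the fixed point $(s_0,m_0)$ satisfies
\begin{equation}\label{E:s0}
\|s_0-S_+-S_-\|_H+|m_0-1|\le C\delta^2,\qquad\|s_0\|_0\le C\delta.
\end{equation}

\emph{Step~3. Its singularities.} For $\epsilon=0$, we have $G=1-\varsigma s^p$ and
$$
S(w)=w(1+\varsigma w^p/4)^{-2/p}.
$$
With $w=\delta e^{-i\xi}$, this function has $p$ singularities per period, at $w=4^{1/p}\omega$, where $\omega^p=-\varsigma$. They are standard, since near such a point $\xi_*$ we have $X=\frac2p\sin\frac{p(\xi-\xi_*)}2$.

Take a rectangle of fixed width greater than $2\pi$, with its lower side at height $H-1$, and with these singularities on its upper side, away from the corners. After translation by $-iH$, this configuration does not depend on $M$. The consequence of Lemma~\ref{L:A} therefore applies, uniformly for large $M$, both to $S_-$ and to $s_0$. By~\eqref{E:s0}, their singularities differ by $O(\delta^2)$.

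The singularity $w_\omega$ of $S$ near $4^{1/p}\omega$ is obtained by letting $S\to\infty$ along the ray $\omega\R_+$ in~\eqref{E:S}. Indeed, this ray corresponds to the negative imaginary axis in the variable $X$. For $p\ge2$, we have
$$
G(\omega t)=1+t^p+(p+2)\epsilon\,\omega^{-1}t^{p-1}+O\big(\epsilon^2(t+t^p)\big),
$$
and hence
$$
\log|w_\omega|=\frac{\log4}p-c_p\epsilon\Real\omega+O(\epsilon^2),\qquad
c_p=\frac{p+2}2\int_0^\infty\frac{t^{p-2}\,\dd t}{(1+t^p)^{3/2}}>0.
$$
The maximum of $\Real\omega$ is attained at one root or at two conjugate roots. Conjugate roots correspond to singularities exchanged by the symmetry $\xi\mapsto-\bar\xi$ of $s_0$. Since $\delta^2=o(\epsilon)$, the lowest singularities of $s_0$ in the upper half-plane are
\begin{equation}\label{E:lowest}
(\xi_*+2\pi\Z)\cup(-\bar\xi_*+2\pi\Z),\qquad\text{for some }\xi_*=iH+O(1).
\end{equation}
This is also true for $p=1$, when there is only one root.

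\emph{Step~4. Small $A$.} Fix a large $M$. We solve~\eqref{E:s} in even $2\pi M$-periodic functions with absolutely convergent Fourier series. The coefficients at the frequencies $0,\pm1$ are kept fixed, and $m$ is an unknown. The right-hand side is odd, so we can integrate once and discard the mean. At $A=0$, the linearization splits into integer and noninteger frequencies. On the former, it is invertible by the contraction of Step~2, used with $H=0$. On the latter, it is invertible because $|m_0-k^2|\ge\nu$ and $\|N'(s_0)\|_0=O(\delta)$. The implicit function theorem gives a solution, smooth in $A$ near $0$.

The derivative of the right-hand side in $A$ has frequencies in $\Z\pm\nu$. Thus, at $A=0$,
$$
\partial_Am=0,\qquad\partial_As=\tfrac12\big(e^{i\nu\xi}f+e^{-i\nu\xi}\tilde f\big),
$$
where $f$ is $2\pi$-periodic and
\begin{equation}\label{E:f}
\big(m_0-(n+\nu)^2\big)\hat f(n)-\widehat{N'(s_0)f}(n)=\frac{4n+2\nu}{n+\nu}\,\widehat{(\epsilon+s_0)}(n).
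\end{equation}
A Neumann series gives $\|f\|_0\le C(\epsilon+\delta/\nu)=o(1)$. The equations for $n=\pm1$ then give $\nu\hat f(\pm1)=\mp2\delta(1+o(1))$. So the part of $F=\nu f-2i\dot s_0$ with frequencies $0,\pm1$ is $o(1)$ in $\|\cdot\|_H$. For $|n|\ge2$, we combine~\eqref{E:f} with the identity $(\partial_\xi^2+m_0-N'(s_0))\dot s_0=0$ to get
$$
\big(m_0-(n+\nu)^2\big)\hat F(n)-\widehat{N'(s_0)F}(n)=O\big(\nu n^2|\hat s_0(n)|\big).
$$
Since $\|N'(s_0)\|_H\le Cw_0$, these equations determine the remaining coefficients by contraction, in $\|\cdot\|_H$ as well as in $\|\cdot\|_0$. Hence $\|F\|_H=o(1)$, that is,
\begin{equation}\label{E:response}
\nu\,\partial_As=-2\sin(\nu\xi)\dot s_0+o(1)\qquad\text{uniformly for }|\Imag\xi|\le H.
\end{equation}
The same construction applies to the even solution $s_0(\cdot-\pi)$, with $f(\cdot-\pi)$ in place of $f$.

\emph{Step~5. Selection of the lowest singularities.} For $t\in\pi\Z$, the point $\xi_*+t$ is a singularity of $s_0$ or of $s_0(\cdot-\pi)$, according to the parity of $t/\pi$. Let $\xi_t(A)$ be its position for small $A$. After translation by $t$, the derivative $\xi_t'(0)$ is a complex-linear function of the variations of $V$ and of the Cauchy data. This function is independent of $t$ and bounded uniformly in $M$. Hence
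$$
\xi_t'(0)=\alpha_+e^{i\nu t}+\alpha_-e^{-i\nu t}
$$
with $\alpha_\pm$ independent of $t$. The variation $\dot s_0$ is a translation, and it displaces the singularity by $-1$. As $\nu\partial_AV=O(\nu)$, estimate~\eqref{E:response} gives $\nu\xi_t'(0)=2\sin(\nu t+i\sigma)+o(1)$, uniformly in $t$. Consequently,
$$
\nu\Imag\xi_t'(0)=c_M\cos(\nu t-x_M),\qquad c_M\to2\sinh\sigma,\quad x_M\to0.
$$

The point $x_M$ cannot lie midway between neighboring points in both grids $2\pi\nu\Z$ and $\pi\nu+2\pi\nu\Z$. Choose the solution $s_0$ or $s_0(\cdot-\pi)$ for whose grid it does not. For small $A<0$, exactly one of the points $\xi_t(A)$ of this solution is lowest, modulo $2\pi M$, and it has $\nu t=o(1)$. The second family in~\eqref{E:lowest} remains the mirror image of the first, and the other singularities remain higher. Below the rectangles, the solution is holomorphic by continuous dependence. In the variable $z=\nu\xi$, we obtain the required singularities, with $\rho=\sigma+o(1)$ and $x_1=o(1)$.

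\emph{Step~6. The twist.} For $A=0$, estimate~\eqref{E:s0} shows that $r-1/(2\pi)$, its first two derivatives on $\R$, and $m_0-1$ are exponentially small in $M$. Thus $r>0$ and, by~\eqref{E:third},
$$
4J^2/r^2=M^2+2p\kappa(2\pi)^{-p}+O(e^{-\sigma M/2}).
$$
In particular, $J^2>0$, and we obtain a steady state. It satisfies $\varphi^\sharp=\varphi$ because $r$ is even. Taking $J>0$, we find
$$
2\gamma=\frac1\pi\int_0^{2\pi}\frac Jr\,\dd x=M+\frac{p\kappa(2\pi)^{-p}}M+O(M^{-3}).
$$
This is not an integer for large $M$, since $\kappa\ne0$. These properties persist for small $A$.
\end{proof}

\section{Motion of the singularities}\label{S:B}

We use the notation of Section~\ref{S:3}. The following lemma shows that~\eqref{E:D} describes the actual displacement for the nonlinear equation.

\begin{lemma}\label{L:B}
Let $w$ be a real Gevrey function on $[0,2T]$ vanishing near $0$. Let $\psi_\e$ solve~\eqref{E:NLS} with $W=W_*+\e w(t)\cos x$ and $\psi_\e(0)=\varphi$, and let $v$ solve~\eqref{E:firstorder}. Then the limits $D(v(T),z_*)$, $z_*\in\cZ$, exist. If their imaginary parts are positive, then for every small $\e>0$ there is $a>\rho$ such that $\psi_\e(T)\in A_a$.
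\end{lemma}

\begin{proof}
We continue the pair $(\psi_\e,\tilde\psi_\e)$ to the upper half-strip by solving the equation as a Cauchy problem in $z$.

\emph{Step~1. Function spaces.} In this proof, a hat denotes the Fourier transform in $t$, and $\langle\tau\rangle=1+|\tau|$. A family $f_\e(t)$ is called \emph{admissible} if $f_0=0$ and, for every $\Lambda$, the map $\e\mapsto\hat f_\e\in L^1(e^{\Lambda\langle\tau\rangle^{2/3}}\dd\tau)$ is smooth near $0$.

Let $\beta\in C_c^\infty(0,2T)$ be a Gevrey function equal to $1$ near $T$. Apply Lemma~\ref{L:jet} with $\mu_n=n^{-1/3}$ and $a=\rho/2$, and use smooth dependence for the lifted equation. A compactly supported function with bounded jet in this space has Fourier transform $O(e^{-c|\tau|^{3/4}})$. So the values at $x=0$ of $\beta(\psi_\e-\varphi)$, $\beta(\tilde\psi_\e-\tilde\varphi)$, and their space derivatives are admissible. We take them as the perturbations of the Cauchy data, and we replace $w$ by $\beta w$. For $t$ near $T$, the resulting solution is a continuation of $(\psi_\e,\tilde\psi_\e)$. Indeed, the equation determines the Taylor coefficients in $z$ from the Cauchy data, locally in $t$.

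Let $\Delta\subset\C$ be a convex domain and $s_0\in\Delta$. For $m\ge0$, let $\cB^m$ be the space of functions $f(t,s)$, holomorphic in $s\in\Delta$, with finite norm
$$
\int_\R\langle\tau\rangle^m\sup_{s\in\Delta}\Big(\exp\big(\Lambda e^{-|s-s_0|}\langle\tau\rangle^{2/3}\big)|\hat f(\tau,s)|\Big)\dd\tau.
$$
It is a Banach algebra and a module over the bounded holomorphic functions of $s$, with constants independent of $\Lambda$. Consider an operator $f\mapsto\int_{s_0}^sK(s,s')f(t,s')\,\dd s'$ with a holomorphic kernel, where the integral is taken along a segment. We use two bounds.
\begin{itemize}
\item[(a)] If $\int_{s_0}^s|K(s,s')|\,|\dd s'|\le C$, its norm on $\cB^m$ is at most $C$.
\item[(b)] If $|K(s,s')|\le Ce^{-|s'-s_0|}$ on these segments, its norm from $\cB^m$ to $\cB^{m+2/3}$ is at most $C/\Lambda$.
\end{itemize}
The first holds because the weight decreases along the segments. The second follows from the inequality
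$$
\int_0^le^{-u}\exp\big(-\Lambda(e^{-u}-e^{-l})\langle\tau\rangle^{2/3}\big)\,\dd u\le\Lambda^{-1}\langle\tau\rangle^{-2/3}.
$$

\emph{Step~2. Regular points.} Let $\Delta$ be a disk in the $z$-plane on which $\varphi,\tilde\varphi$ are holomorphic and bounded. Suppose that the perturbations of the Cauchy data at $s_0$ are admissible. Write
\begin{equation}\label{E:side}
\psi''=-i\partial_t\psi+(W+\kappa r^p)\psi,\qquad
\tilde\psi''=i\partial_t\tilde\psi+(W+\kappa r^p)\tilde\psi,\qquad r=\psi\tilde\psi,
\end{equation}
as a first-order integral system. Place the perturbations of $\psi,\tilde\psi$ in $\cB^1$ and those of $\psi',\tilde\psi'$ in $\cB^{2/3}$. By~(b), the derivative of the integral map at the steady state has norm $O(1/\Lambda)$. For every large $\Lambda$, the implicit function theorem gives a solution that is smooth in $\e$ near $0$. Its Cauchy data at the other points of $\Delta$ are again admissible perturbations.

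Fix a small $\varrho$. Using finitely many disks and the monodromy theorem, we continue the solution to a neighborhood of one period of the strip $0\le\Imag z\le\rho$, with the disks of radius $\varrho/4$ around the singularities removed.

\emph{Step~3. Singular points.} Let $z_*\in\cZ$, let $Z_0$ be the function of Definition~\ref{D:standard}, and put $X_1=-i\varrho/3$. Near $Z_0(X_1)$, write
\begin{equation}\label{E:polar}
\psi=\sqrt b\,X^{-\ell}e^{i\theta},\qquad\tilde\psi=\sqrt b\,X^{-\ell}e^{-i\theta}.
\end{equation}
System~\eqref{E:side} becomes
$$
\theta''=\ell\,\frac{\partial_tX+2X'\theta'}X,\qquad
X''=(\ell+1)\frac{(X')^2-1}X-pX\big(\partial_t\theta+(\theta')^2+W\big).
$$
Take $t$ and $s=\log X$ as independent variables. The unknowns are $z=Z$, $\theta$, $u=\theta'$, and $y=(X')^2-1$. They satisfy
\begin{equation}\label{E:hodo}
\begin{aligned}
\partial_sZ&=X(1+y)^{-1/2},&\qquad\partial_su&=2\ell u-\ell\,\partial_tZ,\\
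\partial_s\theta&=Xu(1+y)^{-1/2},&\partial_sy&=(2\ell+2)y-2pX^2\big(\partial_t\theta-u\,\partial_tZ+u^2+W(t,Z)\big).
\end{aligned}
\end{equation}
The perturbations of their values at $s_0=\log X_1$ are admissible. This follows from Step~2 by solving $X(t,Z)=X_1$ with the implicit function theorem in the weighted algebras of functions of $t$.

Let $\Delta$ be the half-strip $\log\Sigma_\varrho$. The steady state gives a bounded solution of~\eqref{E:hodo} on $\Delta$, with $y=O(\varrho^2)$. For $s'$ on the segment $[s_0,s]$, we have
$$
|e^{s'}|\le Ce^{-|s'-s_0|},\qquad|e^{s-s'}|\le Ce^{-|s-s'|}.
$$
Write~\eqref{E:hodo} in integral form, using the factors $e^{2\ell(s-s')}$ and $e^{(2\ell+2)(s-s')}$ for $u$ and $y$. We seek the perturbations of
$$
Z\ \text{in }\cB^{4/3},\qquad\theta\ \text{in }\cB^1,\qquad y\ \text{in }\cB^{2/3},\qquad u\ \text{in }\cB^{1/3}.
$$
By~(a), the perturbation of $u$ is a bounded linear function of that of $Z$ and of its own initial value, and we eliminate it. The sources in the equations for $Z$, $\theta$, and $y$ then lie in $\cB^{2/3}$, $\cB^{1/3}$, and $\cB^0$, respectively. Each contains a factor $X$, so~(b) applies. The derivative of the integral map again has norm $O(1/\Lambda)$. For large $\Lambda$, we obtain a solution on $\Delta$ that is smooth in $\e$ near $0$. By uniqueness of Taylor coefficients, it continues the solution of Step~2.

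\emph{Step~4. Conclusion.} Set $t=T$. For small $\varrho$ and $\e$, we have $|\partial_XZ-1|\le1/10$. The limit $z_*(\e)$ of $Z$ as $X\to0$ therefore exists. It is smooth in $\e$, because $Z$ is smooth in $\e$ for the uniform norm. Differentiating the identity $r(T,Z)=bX^{-2\ell}$ at $\e=0$ gives
$$
\partial_\e Z=-\frac{\varphi^-v^+(T)+\varphi^+v^-(T)}{r'}\circ Z_0.
$$
Hence the limit~\eqref{E:D} exists, and $z_*(\e)=z_*+\e D(v(T),z_*)+O(\e^2)$.

If $\Imag D(v(T),z_*)>0$, then $\Imag z_*(\e)>\rho$ for small $\e>0$. By~\eqref{E:sector} and~\eqref{E:polar}, the functions $\psi_\e(T)$ and $\tilde\psi_\e(T)$ are holomorphic on a sector that contains the closed half-disk $\{|z-z_*|\le\varrho/3,\ \Imag z\le\rho\}$. With Step~2, both are holomorphic near the whole strip $0\le\Imag z\le\rho$. Thus $\psi_\e(T)$ is holomorphic near $|\Imag z|\le\rho$, and~\eqref{E:Cauchy} completes the proof.
\end{proof}

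\end{document}
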